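\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cat}{\mathsf{C}}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\avg}{\operatorname{avg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the Number of Spanning Trees of a Planar Graph\\ without Triangles and Quadrilaterals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a 3-connected planar graph with $n$ vertices and no triangular or quadrilateral face has at most $\beta^{n-1}$ spanning trees, where
\[
\beta=(2+\sqrt3)^{2/9}\,e^{20\Cat/(9\pi)}=2.56144\ldots
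\]
and $\Cat$ is Catalan's constant. The base $\beta$ is best possible: it is attained by the Cairo pentagonal tiling. The bound of Buchin and Schulz had base $2.71567$. Our bound holds for every planar multigraph with at most $5(n-1)/3$ edges. By duality it also gives the exact growth rate $4.0994\ldots$ for planar graphs of maximum degree five. The proof rests on an exact formula for the logarithm of the number of spanning trees and needs no computer.
\end{abstract}

\section{Introduction}

The number $t(G)$ of spanning trees of a graph $G$ is a cofactor of its Laplacian matrix. For a planar graph it therefore governs the denominators in Tutte's spring embedding, and through them the size of the integer realizations of 3-polytopes constructed in~\cite{RRS}. The most expensive case of that construction is a polytope all of whose faces have at least five sides.

Following Buchin and Schulz~\cite{BS}, we write $T(n)$ for the maximum of $t(G)$ over simple planar graphs with $n$ vertices. We write $T_4(n)$ for the maximum over the 3-connected ones without triangular faces, and $T_5(n)$ if quadrilateral faces are excluded as well. The best possible bases for upper bounds are
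\[
\alpha=\limsup_n T(n)^{1/n},\qquad \alpha_4=\limsup_n T_4(n)^{1/n},\qquad \alpha_5=\limsup_n T_5(n)^{1/n}.
\]

Rib\'o Mor and Rote~\cite{Ribo,Rote} proved $\alpha\le 16/3$, $\alpha_4\le3.53$ and $\alpha_5\le 2.848$, and they used lattices to obtain lower bounds. Buchin and Schulz refined their outgoing edge approach and reached
\[
\alpha\le5.28515,\qquad \alpha_4\le3.41619,\qquad \alpha_5\le2.71567 .
\]
The first of these is still quoted as the record in recent work~\cite{Jain}. The natural candidates for the three problems are the triangular lattice, the square lattice and the Cairo pentagonal tiling. Their logarithmic growth rates are $1.61533$, $1.16624$ and $0.94057$; see~\cite{Wu,CW} and the table in~\cite{CK}.

The third problem differs in kind from the other two. The triangular and the square lattice are isoradial, and their growth rates are given by Kenyon's local formula~\cite{Ken}, in which all edges are treated alike. The Cairo tiling has two kinds of vertices and two kinds of edges. At its edge density the same formula gives $2.574\ldots$, which is too large. A sharp bound has to account for the loss caused by mixing the degrees three and four, and it has to show that no other mixture loses less.

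\paragraph{Overview.}
In Section~\ref{sec:approach} we let the outgoing edge of every vertex depend on a time $s\in(0,1)$. For a suitable choice, $\log t(G)$ is \emph{exactly} a sum of one term per half-edge (Sections~\ref{sec:heights} and~\ref{sec:entropy}). In Section~\ref{sec:local} we show that a holomorphic family of triangles gives a sharp linear upper bound for such a term. A charging scheme in Section~\ref{sec:charging} reduces the problem to finding three families that satisfy a list of constraints. In Section~\ref{sec:solve} we write these families down and show that the resulting bound equals the growth rate of the Cairo tiling.

\paragraph{Results.}
The main result is $\alpha_5=\beta$ (Theorem~\ref{thm:main}). The upper bound uses only planarity and the number of edges. The examples for the lower bound have girth five, so the answer is the same if all short cycles are forbidden and not only short faces. Section~\ref{sec:further} lists by-products: the exact growth rate for maximum degree five, and the values of $\alpha$ and $\alpha_4$, which come from the constant families of triangles.

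\section{Time-dependent outgoing edges}\label{sec:approach}

We use a few standard facts about the Hardy space $H^2$ of the upper half-plane $\HH$; see~\cite{Gar}. Integrals without limits are over $(0,1)$, functions on $(0,1)$ are extended by zero, and relations between them hold almost everywhere. For real $a\in L^2(\RR)$ the Cauchy transform
\[
\hat a(\zeta)=\int_\RR\frac{a(s)}{s-\zeta}\,ds
\]
lies in $H^2$. Its boundary values are $\tilde a+i\pi a$, where $\tilde a$ is the principal value of the integral. The form $\langle a,b\rangle=\int a\tilde b$ is antisymmetric and continuous on $L^2(0,1)$. The product of two $H^2$ functions has integral zero over $\RR$. Finally,
\begin{itemize}
\item[(F)] if $g$ is holomorphic on $\HH$, $\Im g$ is bounded, and $g(\zeta)=O(1/|\zeta|)$ at infinity, then $g$ is the Cauchy transform of the boundary function $\Im g/\pi$. In particular $g\in H^2$.
\end{itemize}

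A \emph{half-edge} is a pair $(e,v)$ of an edge and one of its ends. A pair $(a,y)$ of measurable functions on $(0,1)$ is \emph{admissible} if $a\ge0$, $y\ge-\frac12$ and $a+y\le\frac12$.

\begin{proposition}\label{prop:formula}
Let $G$ be a connected loopless planar multigraph with at least three vertices, and let $v_0$ be a vertex. There are admissible pairs $(a_{e,v},y_{e,v})$, one for each half-edge, such that
\begin{enumerate}
\item $y_{e,u}=-y_{e,v}$ for every edge $e=uv$,
\item $\sum_{e\ni v}a_{e,v}$ equals $1$ for $v\neq v_0$ and $0$ for $v=v_0$,
\item $\log t(G)=\sum_{(e,v)}\langle a_{e,v},y_{e,v}\rangle$.
\end{enumerate}
\end{proposition}

The value $a_{e,v}(s)$ will indicate whether $e$ is the outgoing edge of $v$ at time $s$. We prove the proposition after three lemmas.

\subsection{The roots of the height polynomials}\label{sec:heights}

Assume for now that $G$ is also 2-connected, and fix a plane embedding. Put a white node on every edge and a black node on every vertex and in every face. Join each white node by four \emph{links} to its two ends and its two faces. The faces of this bipartite plane graph are quadrilaterals, which we call \emph{corners}. Choose a face $f_0$ of $G$ at $v_0$, and let $B$ be the graph left after deleting the nodes $v_0$ and $f_0$. Its bounded faces are the corners that contain neither $v_0$ nor $f_0$. We call them \emph{inner} corners.

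By Temperley's bijection~\cite{KPW}, the spanning trees of $G$ correspond to the perfect matchings of $B$. One orients the tree towards $v_0$ and the dual tree towards $f_0$, and matches every black node of $B$ with its outgoing edge. Both $G$ and its dual are loopless and stay connected when a vertex is deleted. Hence $B$ is connected. Moreover every link of $B$ lies in a perfect matching: make its black end a leaf of the tree or of the dual tree.

Give the links $\varepsilon$ of $B$ positive weights $w_\varepsilon$. Let $Z(w)=\sum_M w(M)$, where $M$ ranges over the perfect matchings and $w(M)=\prod_{\varepsilon\in M}w_\varepsilon$. We pick $M$ with probability $w(M)/Z(w)$ and write $\chi_\varepsilon$ for the indicator of $\varepsilon\in M$. It is zero for the deleted links. Fix a matching $M_0$ with indicators $\chi^0_\varepsilon$. Direct all links from white to black, and let $l(\varepsilon)$ and $r(\varepsilon)$ be the corners to the left and right of $\varepsilon$. Since $\chi-\chi^0$ is a circulation, there are unique integer \emph{heights} $h_c$, zero on the corners that are not inner, with
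\begin{equation}\label{eq:height}
\chi_\varepsilon=\chi^0_\varepsilon+h_{l(\varepsilon)}-h_{r(\varepsilon)} .
\end{equation}
The \emph{height polynomial} of a corner $c$ is the Laurent polynomial $P_c(x)=\EE[x^{h_c}]$.

We use Kasteleyn's theorem~\cite{Kas} in the following form. Suppose that the bounded faces of a connected plane bipartite graph are bounded by cycles whose lengths are divisible by four. Then the edges can be signed so that the product around each bounded face is $-1$. For every such signing, all perfect matchings appear with the same sign in the determinant of the signed biadjacency matrix.

For an inner corner $c$ take a simple dual path from the outer face of $B$ to $c$. Put $\gamma_\varepsilon=1$ if it crosses $\varepsilon$ from right to left, $\gamma_\varepsilon=-1$ if it crosses the other way, and $\gamma_\varepsilon=0$ otherwise. Then $h_c=\sum\gamma_\varepsilon(\chi_\varepsilon-\chi^0_\varepsilon)$. Let $K(x)$ be the Kasteleyn matrix with entries $\pm w_\varepsilon x^{\gamma_\varepsilon}$. Its determinant equals $P_c(x)$ up to a nonzero constant and a power of $x$.

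The next lemma is a one-variable relative of the Harnack property of dimer spectral curves~\cite{KOS}. We include a direct proof.

\begin{lemma}\label{lem:real}
$P_c$ has no zero outside $(-\infty,0]$.
\end{lemma}
\begin{proof}
We may assume that $c$ is inner. First let $x=|x|e^{i\varphi}$ with $|\varphi|<\pi/2$. Expand $|P_c(x)|^2$ as a sum over pairs $M,M'$ and group the pairs by their multiset union. Within a group, $w(M)w(M')$ and $h_c(M)+h_c(M')$ are constant. Each cycle of the union that surrounds $c$ contributes $\pm1$ to $h_c(M)-h_c(M')$, and exchanging $M$ and $M'$ along the cycle flips this sign. So each group contributes a positive multiple of a power of $\cos\varphi$, and $P_c(x)\ne0$. This argument applies to any plane bipartite graph with a perfect matching.

Now let $x\neq0$ be a zero. Consider the $j$-fold cyclic cover of $B$ branched at $c$ and at the outer face. It is a plane graph whose bounded faces are quadrilaterals and one $4j$-gon. Lift the weights and signs, and multiply the signs along one lift of the dual path by $(-1)^{j+1}$. This gives a Kasteleyn signing. The matrix of the cover for the $4j$-gon, in the variable $X$, arises from $K$ by substituting for its variable a $j\times j$ cyclic shift matrix with one entry $1$ replaced by $(-1)^{j+1}X$. The eigenvalues of this shift are the $j$-th roots of $(-1)^{j+1}X$. Hence the height polynomial of the cover vanishes at $X=-(-x)^j$. Unless $x$ is negative, some $j$ gives $\Re X>0$, contrary to the first paragraph.
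\end{proof}

Let $d_c$ be the least value of $h_c$. Since $P_c(1)=1$, we can write
\[
P_c(x)=x^{d_c}\prod_j(1-s_{c,j}+s_{c,j}x),\qquad 0<s_{c,j}<1 .
\]
We now replace the random matching by a time $s\in(0,1)$. Put
\[
h_c(s)=d_c+\#\{j: s_{c,j}>s\},
\]
and define $\chi_\varepsilon(s)$ by~\eqref{eq:height}. Then $\int h_c(s)\,ds=\EE h_c$, and so $\int\chi_\varepsilon(s)\,ds=\Pr[\varepsilon\in M]$. Direct integration gives
\begin{equation}\label{eq:cauchy}
\exp\hat h_c(\zeta)=P_c(x),\qquad
\exp\hat\chi_\varepsilon(\zeta)=x^{\chi^0_\varepsilon}\,\frac{P_{l(\varepsilon)}(x)}{P_{r(\varepsilon)}(x)},
\qquad\text{where } x=1-\frac1\zeta .
\end{equation}

\begin{lemma}\label{lem:matching}
For almost every $s$, the numbers $\chi_\varepsilon(s)$ are the indicators of a perfect matching of $B$.
\end{lemma}
\begin{proof}
They are integers, they vanish on the deleted links, and by~\eqref{eq:height} they sum to $1$ around every node of $B$. It remains to show $\chi_\varepsilon(s)\ge0$. Let $A_0=\EE[x^{h_{r(\varepsilon)}}(1-\chi_\varepsilon)]$ and $A_1=\EE[x^{h_{r(\varepsilon)}}\chi_\varepsilon]$. Then
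\[
\exp\hat\chi_\varepsilon=(A_0+xA_1)/(A_0+A_1).
\]
The claim is clear if $A_0$ or $A_1$ is identically zero, so assume otherwise.

Apply Lemma~\ref{lem:real} with $w_\varepsilon$ multiplied by any $\rho>0$. It shows that $A_0+\rho A_1$ and $A_0+\rho xA_1$ have no zero outside $(-\infty,0]$. By Hurwitz's theorem neither have $A_0$ and $A_1$. So on this slit plane both $Q=A_1/A_0$ and $xQ$ avoid $(-\infty,0]$, and they are positive for $x>0$. Their principal arguments therefore satisfy $\arg(xQ)=\arg x+\arg Q$. On $\HH$ we get $\arg Q<\pi-\arg x$ and $\arg(xQ)>\arg x-\pi$. Both bounds tend to $0$ at the negative axis, and both arguments vanish on the positive axis. The maximum principle for bounded harmonic functions gives $\arg Q\le0\le\arg(xQ)$ on $\HH$. Hence
\[
\Im\hat\chi_\varepsilon=\arg(1+xQ)-\arg(1+Q)\ge0\quad\text{on }\HH .
\]
The boundary values of the left side are $\pi\chi_\varepsilon(s)$.
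\end{proof}

\subsection{An exact formula for the entropy}\label{sec:entropy}

For an edge $e$ of $G$, let $\chi_1,\dots,\chi_4$ be the functions $\chi_\varepsilon(s)$ of its four links in counterclockwise order, with indices taken modulo four. Define
\[
S=\frac12\sum_e\sum_{j=1}^4\langle\chi_j,\chi_{j+1}\rangle
 =\frac12\sum_e\langle\chi_1-\chi_3,\chi_2-\chi_4\rangle .
\]

\begin{lemma}\label{lem:entropy}
$S$ equals the entropy $H=-\sum_M\Pr[M]\log\Pr[M]$.
\end{lemma}
\begin{proof}
We show that $S$ and $H$ have the same differential at generic weights.

\emph{Generic weights.} The polynomial $Z(w)$ is homogeneous and linear in the variables at each node of $B$. In a factorization, all variables at one node must therefore lie in the same factor. Since every variable occurs and $B$ is connected, $Z$ is irreducible. The substitution $w_\varepsilon\mapsto w_\varepsilon x^{\gamma_\varepsilon}$ is an automorphism of $\RR[w][x^{\pm1}]$, so $Z(w)P_c(x)$ is irreducible in this ring.

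Let $c$ be inner and let $c'$ share a link with $c$. This link lies in some perfect matchings but not in all, since its white end has another link in $B$. So $h_c-h_{c'}$ is not constant, and $ZP_c$ and $ZP_{c'}$ are not associates. Taking discriminants and resultants, we find a nonzero polynomial in $w$ outside whose zero set the following holds: for each $c$ the $s_{c,j}$ are distinct, and they differ from the $s_{c',j'}$ of all adjacent corners. At such weights the $s_{c,j}$ are smooth functions of $w$.

\emph{The derivative of $S$.} Suppose that only $h_c$ is changed, by a function $g$. If $c$ lies between the links $1$ and $2$ of $e$, then $\chi_1$ changes by $g$ and $\chi_2$ by $-g$. The term of $e$ in $S$ changes by
$\frac12\langle g,\chi_1+\chi_2-\chi_3-\chi_4\rangle=\langle g,\chi_1+\chi_2-\frac12\rangle$.
Let $\varepsilon_1,\dots,\varepsilon_4$ be the links around $c$, where $c$ is to the left of $\varepsilon_1$ and $\varepsilon_3$. Adding the contributions of the two white nodes of $c$, we see that $S$ changes by $\langle g,\kappa\rangle$ with $\kappa=\sum_\nu\chi_{\varepsilon_\nu}-1$. The function $\kappa$ involves only the heights of the corners adjacent to $c$. So at generic weights $S$ is a smooth function of the roots, and $\partial S/\partial s_{c,j}=\tilde\kappa(s_{c,j})$.

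Put $F_\nu=\EE[x^{h_c}\chi_{\varepsilon_\nu}]$. From~\eqref{eq:height} and~\eqref{eq:cauchy},
\[
\exp\hat\kappa=\frac1x\cdot
\frac{(P_c+(x-1)F_2)\,(P_c+(x-1)F_4)}{(P_c+(x^{-1}-1)F_1)\,(P_c+(x^{-1}-1)F_3)} .
\]
At $\zeta=s_{c,j}$ we have $P_c=0$, and the four brackets are nonzero by genericity. The right side becomes $xF_2F_4/(F_1F_3)$. Up to a common factor, $F_\nu$ is the entry of $K(x)$ at $\varepsilon_\nu$ times its cofactor. Since $K(x)$ is singular, its cofactor matrix has rank at most one. The four links form a $2\times2$ submatrix, so the cofactors cancel in $F_2F_4/(F_1F_3)$. The dual path ends in $c$, so $\gamma_{\varepsilon_1}+\gamma_{\varepsilon_3}-\gamma_{\varepsilon_2}-\gamma_{\varepsilon_4}=1$, and the powers of $x$ cancel too. Taking absolute values gives
\[
\frac{\partial S}{\partial s_{c,j}}=\log\frac{w_{\varepsilon_2}w_{\varepsilon_4}}{w_{\varepsilon_1}w_{\varepsilon_3}} .
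\]
With $p_\varepsilon=\int\chi_\varepsilon=\Pr[\varepsilon\in M]$ this says $dS=-\sum\log w_\varepsilon\,dp_\varepsilon$. On the other hand, $H=\log Z-\sum p_\varepsilon\log w_\varepsilon$ and $d\log Z=\sum p_\varepsilon\,d\log w_\varepsilon$. Hence $dH=dS$.

\emph{The constant.} The $s_{c,j}$ are the roots of a monic polynomial in $\zeta$ of fixed degree whose coefficients are linear in the probabilities $\Pr[M]$. So the functions $\chi_\varepsilon\in L^2$, and with them $S$, depend continuously on the distribution of $M$ and extend continuously to limits of such distributions. A segment between two generic weight vectors contains only finitely many non-generic ones. Thus $H-S$ is constant. Let the weights outside $M_0$ tend to zero. Then $H\to0$, and each $\chi_\varepsilon$ tends to a constant, so $S\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formula}]
Add edges to $G$ until it is a 2-connected loopless plane multigraph. Let the weights of the links between the new edges and their ends tend to $0$, and keep all other weights equal to $1$. In the limit the matching encodes a uniform spanning tree of $G$. By continuity the limit functions still describe perfect matchings, and $S=\log t(G)$.

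For $e=uv$ number the links so that link $1$ goes to $u$ and link $3$ to $v$. For a new edge $\chi_1=\chi_3=0$, so it contributes nothing. For an edge of $G$ put
\[
a_{e,u}=\chi_1,\quad y_{e,u}=\tfrac12-\chi_1-\chi_4,\qquad
a_{e,v}=\chi_3,\quad y_{e,v}=\tfrac12-\chi_3-\chi_2 .
\]
These pairs are admissible and have the first two properties. Since $y_{e,u}=\frac12(\chi_2-\chi_4)-\frac12(\chi_1-\chi_3)$, the two half-edges together contribute $\frac12\langle\chi_1-\chi_3,\chi_2-\chi_4\rangle$. This gives the third property.
\end{proof}

\subsection{Bounding the contribution of a half-edge}\label{sec:local}

The values of an admissible pair describe a triangle, possibly degenerate, with angles $\pi a$, $\pi(\frac12+y)$ and $\pi(\frac12-a-y)$. With the Lobachevsky function $L(\theta)=-\int_0^\theta\log|2\sin u|\,du$ put
\[
\Lambda(a,y)=\frac{L(\pi a)+L(\pi(\frac12+y))+L(\pi(\frac12-a-y))}{\pi},\qquad
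\Phi(a,y)=\langle a,y\rangle+\int\Lambda(a,y).
\]
The function $\Lambda$ is concave in $a\in[0,\frac12-y]$ and vanishes at both ends. So $\Lambda\geq0$ and $\langle a,y\rangle\le\Phi(a,y)$.

A \emph{shape} is a holomorphic map $q\colon\HH\to\HH$ that extends continuously, with values in $\HH$, to $\RR\setminus\{0,1\}$ and to $\infty$. The triangle with vertices $0,1,q(s)$ defines an admissible pair $(a_q,y_q)$ and two \emph{multipliers} on $(0,1)$:
\[
a_q=-\frac{\arg(1-q)}\pi,\quad y_q=\frac{\arg q}\pi-\frac12,\qquad
\lambda_q=\log|q|-\tilde y_q,\quad \mu_q=\log|1-q|+\tilde a_q .
\]
The multipliers lie in $L^2(0,1)$ because $\log q$ and $\log(1-q)$ have bounded imaginary parts.

The next proof combines two known devices. One is the Legendre duality between $L$ and the dilogarithm $\Li$, as used for circle patterns~\cite{BobS}. The other is the use of harmonic functions to prove sharp inequalities for the Hilbert transform~\cite{Pich}.

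\begin{lemma}\label{lem:local}
For every shape $q$, the pair $(a_q,y_q)$ maximizes $\Phi(a,y)+\int\lambda_qa+\int\mu_qy$ over all admissible pairs.
\end{lemma}
\begin{proof}
Let $\Psi(u)=\frac1\pi\Im\Li(e^u)$ for $0<\Im u<\pi$, extended continuously to the closed strip. We claim that for real $\ell$ and $|y|\le\frac12$,
\begin{equation}\label{eq:legendre}
\max_{0\le a\le1/2-y}\big(\Lambda(a,y)+a\ell\big)=\Psi(u),\qquad u=\ell+i\pi(\tfrac12+y).
\end{equation}
For $|y|<\frac12$ the maximizer satisfies $e^\ell=\sin(\pi a)/\sin(\pi(\frac12-a-y))$. By the law of sines it is $a=-\arg(1-e^u)/\pi$. This number is the $\ell$-derivative of both sides of~\eqref{eq:legendre}, and both sides tend to $0$ as $\ell\to-\infty$. The cases $y=\pm\frac12$ follow by continuity. In particular $\Psi$ is convex in $\ell$.

Let $(a,y)$ be admissible. Put $u=\log q$, $g=y-y_q$ and $D=\hat g$. On $(0,1)$ we have $u+D=\lambda_q+\tilde y+i\pi(\frac12+y)$. So~\eqref{eq:legendre} gives
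\begin{equation}\label{eq:step1}
\Phi(a,y)+\int\lambda_qa\le\int\Psi(u+D),\qquad
\Phi(a_q,y_q)+\int\lambda_qa_q=\int\Psi(u).
\end{equation}
On $\RR\setminus[0,1]$ the function $D$ is real. The maximum principle now shows $0<\Im(u+D)<\pi$ on $\HH$, and we can define
\[
R=\Li(e^{u+D})-\Li(e^u)+D\log(1-e^u)
 =D\int_0^1\big(\log(1-e^u)-\log(1-e^{u+\rho D})\big)\,d\rho .
\]
The last integral has bounded imaginary part. It is $O(1/|\zeta|)$ at infinity, because $D$ is and $q(\infty)\in\HH$. By (F) it lies in $H^2$, and therefore $\int_\RR R=0$.

On $\RR\setminus[0,1]$ we have $\frac1\pi\Im R=\Psi(u+D)-\Psi(u)-D\,\partial_\ell\Psi(u)\ge0$ by convexity. Hence
\[
0\ge\frac1\pi\int\Im R=\int\big(\Psi(u+D)-\Psi(u)-a_q\tilde g+g\log|1-q|\big)
=\int\Psi(u+D)-\int\Psi(u)+\int\mu_qg .
\]
Together with~\eqref{eq:step1} this proves the lemma.
\end{proof}

We write $M_q$ for the maximum in Lemma~\ref{lem:local}. Thus every admissible pair satisfies
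\begin{equation}\label{eq:halfedge}
\langle a,y\rangle\le M_q-\int\lambda_qa-\int\mu_qy .
\end{equation}

\subsection{A charging scheme for light and heavy vertices}\label{sec:charging}

The Cairo tiling has three kinds of half-edges. They lead from degree $3$ to degree $3$, from $3$ to $4$, and from $4$ to $3$. Per three vertices there are $2$, $4$ and $4$ of them. Accordingly we look for three shapes $q_0,q_1,q_2$. We write $a_j,y_j,\lambda_j,\mu_j,M_j$ for their data and put
\[
\Sigma=2\Phi(a_0,y_0)+4\Phi(a_1,y_1)+4\Phi(a_2,y_2).
\]
The constraints are
\begin{gather}
y_0=0,\qquad y_1+y_2=0,\qquad a_0+2a_1=1,\qquad 4a_2=1, \tag{A}\label{eq:A}\\
\mu_1=\mu_2,\qquad \lambda_0=\lambda_1\ge\lambda_2. \tag{B}\label{eq:B}
\end{gather}

\begin{lemma}\label{lem:charging}
If three shapes satisfy \eqref{eq:A} and \eqref{eq:B}, then every planar multigraph $G$ with $n$ vertices and $m\le5(n-1)/3$ edges has $t(G)\le e^{(n-1)\Sigma/3}$.
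\end{lemma}
\begin{proof}
We first compare the maxima $M_j$ by inserting test pairs into Lemma~\ref{lem:local}. The pair $(0,0)$ gives $M_2\ge0$. The pair $(a_0,0)$ gives $M_1\ge M_0$. Inserting $(a_1,y_1)$ and $(a_2,y_2)$ for the shape $q_0$ and adding gives
\[
2M_0\ge\Phi(a_1,y_1)+\Phi(a_2,y_2)+\int\lambda_0(a_1+a_2)\ge M_1+M_2 .
\]
So $M'=M_1+M_2-M_0$ satisfies $0\le M'\le M_0$.

It suffices to prove $\log t(G)\le n\Sigma/3+O(1)$ for connected loopless $G$ with $n\geq3$. Indeed, gluing $j$ copies of a graph at one vertex multiplies $n-1$, $m$ and $\log t(G)$ by $j$, and we can let $j\to\infty$.

Call $\lfloor2n/3\rfloor$ vertices of smallest degree \emph{light} and the others \emph{heavy}. Let $D_l$ and $D_h$ be the degree sums of the two classes. Then $D_l+D_h\le10n/3$. We also have $D_l\le2n$: either all light degrees are at most $3$, or all heavy degrees are at least $4$ and so $D_h\ge4n/3$.

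Apply~\eqref{eq:halfedge} to the half-edges in Proposition~\ref{prop:formula}. At a heavy vertex use $q_2$. At a light vertex use $q_0$ if the other end is light and $q_1$ if it is heavy. The two halves of any edge get the same $\mu$, so the $\mu$-terms cancel. All half-edges at a vertex get the same $\lambda$, so each vertex other than $v_0$ contributes $-\int\lambda_0$ or $-\int\lambda_2$. At most $D_h$ half-edges use $q_1$, and we charge their excess $M_1-M_0\geq0$ to the heavy end. The terms $M_j$ then add up to at most
\[
D_lM_0+D_hM'=(D_l+D_h)M'+D_l(M_0-M')\le\tfrac{10n}3M'+2n(M_0-M').
\]
Consequently
\[
\log t(G)\le\frac n3\Big(2M_0+4M_1+4M_2-2\int\lambda_0-\int\lambda_2\Big)+O(1).
\]
By \eqref{eq:A} and \eqref{eq:B} the bracket equals $\Sigma$.
\end{proof}

\section{Solving the constraints}\label{sec:solve}

We construct a one-parameter family of triples. Its last member satisfies the constraints, and the other members serve to compute $\Sigma$. For $0<\delta\le\pi/6$ put
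\[
k=\tan\delta,\qquad W=\frac{2k^2}{1-k^2}\in(0,1],\qquad \omega=(1-1/\zeta)^{\delta/\pi}.
\]
The value $W=1$ corresponds to $\delta=\pi/6$. The function $\omega$ maps $\HH$ to the sector $0<\arg\omega<\delta$. It is positive on $\RR\setminus[0,1]$, has argument $\delta$ on $(0,1)$, and equals $1$ at infinity. Define
\begin{gather*}
E=\frac{(1+k)\omega+1-k}{(1-k)\omega+1+k},\qquad
V=\frac{4\omega}{(\omega+1)\big((1+k)\omega+1-k\big)},\\
N=1+\frac{(\omega+1)\big((1-ik)\omega+1+ik\big)}{2W\omega},
\end{gather*}
and
\[
q_0=\frac i2\Big(N-\frac1N\Big),\qquad q_1=WVq_0,\qquad q_2=1-E(1-q_1).
\]

\begin{lemma}\label{lem:shapes}
The functions $q_0,q_1,q_2$ are shapes. They satisfy \eqref{eq:A} and
\[
\mu_1=\mu_2,\qquad \lambda_1=\lambda_0+\log W,\qquad 4\int a_1=1+\frac{4k\delta}\pi .
\]
Moreover $|y_1|$ and $|a_1-\frac14|$ are at most $\delta/\pi$. For $W=1$ the shapes satisfy \eqref{eq:B}.
\end{lemma}
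\begin{proof}
On the closed sector, $0\le\arg E\le\delta$ and $|\arg V|\le\delta$. Both $E$ and $V$ are positive on $\RR\setminus[0,1]$ and equal $1$ at infinity. Since $1\pm ik=e^{\pm i\delta}/\cos\delta$,
\begin{equation}\label{eq:N}
N=1+\frac1{2W}\Big(2+\frac{\omega e^{-i\delta}+\omega^{-1}e^{i\delta}}{\cos\delta}\Big).
\end{equation}
So $\Re N>1$, and $q_0$ is a shape. The definitions give
\[
WV(N-1)=\frac{2\big((1-ik)\omega+1+ik\big)}{(1+k)\omega+1-k}=(1-i)(1+i/E).
\]
With $\tau=1/N$ it follows that
\begin{equation}\label{eq:q}
\begin{gathered}
q_1=\tfrac{1+i}2(1+\tau)(1+i/E),\qquad
q_2=\tfrac{1+i}2\big(1+i\tau+i(1-i\tau)E\big),\\
1-q_2=\tfrac{1-i}2\big(1+\tau+(1-i\tau)E\big).
\end{gathered}
\end{equation}

\emph{Values on $(0,1)$.} Write $\omega=\rho e^{i\delta}$, $\sigma=\rho+1/\rho$ and $\eta=\arg E$. The numerator of $E$ times the conjugate of its denominator is
\begin{equation}\label{eq:product}
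\rho\big((1-k^2)\sigma+2(1+k^2)\cos\delta+4ik\sin\delta\big).
\end{equation}
Comparison with~\eqref{eq:N} shows $N=\cot\eta$. Hence $q_0=i\cot2\eta$ and $(1-i\tau)E=|E|/\cos\eta>0$. By~\eqref{eq:q}, $\arg(1-q_2)=-\pi/4$, and so $\arg(1-q_1)=-\pi/4-\eta$. In particular $q_1,q_2\in\HH$ on $(0,1)$.

The bounded harmonic function $\arg V+\arg q_0$ now has all its boundary values in $(0,\pi)$. So $q_1$ is a shape. Likewise $\arg E+\arg(1-q_1)$ has its boundary values in $(-\pi,0)$, so $q_2$ is a shape. We have found
\[
a_0=\frac12-\frac{2\eta}\pi,\quad a_1=\frac14+\frac\eta\pi,\quad a_2=\frac14,\qquad
y_0=0,\quad y_1=\frac{\arg V}\pi .
\]
Since $(1+i\tau)/(1-i\tau)=E/\overline E$ on $(0,1)$, equation~\eqref{eq:q} also gives
\begin{equation}\label{eq:q2}
q_2=i\,\frac{1+i}2\,\frac{|E|}{\cos\eta}\;\overline{(1+i/E)} .
\end{equation}
Thus $q_1q_2<0$, which means $y_1+y_2=0$. This proves \eqref{eq:A} and the bounds on $y_1$ and $a_1$.

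\emph{Multipliers.} By (F), $\log V$ is the Cauchy transform of $y_1$, and $\log E$ is that of $\eta/\pi=a_1-a_2$. Therefore
\[
\lambda_1-\lambda_0=\log|WV|-\tilde y_1=\log W,\qquad
\mu_2-\mu_1=\log|E|-(\tilde a_1-\tilde a_2)=0 .
\]
At infinity $\log E\sim k\log\omega\sim-k\delta/(\pi\zeta)$. So $\int\eta=k\delta$, which gives the value of $\int a_1$.

Finally let $W=1$. Then $N=2+\sigma/\sqrt3$ and $|\omega+1|^2=\rho(\sigma+\sqrt3)$, and~\eqref{eq:product} has modulus $2\rho/(\sqrt3\sin\eta)$. Hence $|EV^2|=8\sqrt3\sin\eta/(\sigma+\sqrt3)$. Using \eqref{eq:q}, \eqref{eq:q2} and $\sigma\ge2$ we get
\[
e^{\lambda_1-\lambda_2}=\frac{|q_1|}{|q_2|\,|V|^2}=\frac{(N+1)\sin\eta}{|EV^2|}
=\frac{(\sigma+3\sqrt3)(\sigma+\sqrt3)}{24}>1 .\qedhere
\]
\end{proof}

To evaluate $\Sigma$ we compare it with
\[
z(W)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}
\log\Big(4(2+W)^2-4(1+W+\cos\varphi)(1+W+\cos\psi)\Big)\,d\varphi\,d\psi .
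\]
An elementary calculation, given in Appendix~A, shows
\begin{equation}\label{eq:z}
\frac{dz}{d\log W}=\frac{4k\delta}\pi,\qquad \lim_{W\to0}z(W)=\frac{8\Cat}\pi,\qquad z(1)=3\log\beta .
\end{equation}

\begin{lemma}\label{lem:value}
For $W=1$ we have $\Sigma=z(1)$.
\end{lemma}
\begin{proof}
Write $\Sigma(W)$ for the value of the triple with parameter $W$. Put $b(W)=4k\delta/\pi$ and $U(W)=\Sigma(W)+b(W)\log W$. Insert the three pairs with parameter $W$ into Lemma~\ref{lem:local} for the three shapes with parameter $W'$, and add the inequalities with weights $2,4,4$. By Lemma~\ref{lem:shapes} the multipliers cancel, apart from the term with $\log W'$. What remains is $\Sigma(W)+b(W)\log W'\le U(W')$, that is,
\[
U(W')-U(W)\ge b(W)(\log W'-\log W).
\]
The same holds with $W$ and $W'$ exchanged. Since $b$ is continuous, $dU/d\log W=b$. By~\eqref{eq:z} the difference $U-z$ is constant.

As $W\to0$, the three pairs tend uniformly to $(\frac12,0)$, $(\frac14,0)$, $(\frac14,0)$, and $b(W)\log W\to0$. We have $\Lambda(\frac12,0)=0$ and $\Lambda(\frac14,0)=2L(\pi/4)/\pi=\Cat/\pi$. So $U\to8\Cat/\pi$, and $U=z$.
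\end{proof}

It remains to match the bound. The integral $z(1)$ is the known growth constant of the Cairo tiling per three vertices. We derive this for completeness, and we check that the tiling can be closed up within the required class.

\begin{lemma}\label{lem:lower}
There are 3-connected planar graphs $G_j$ of girth five with $n_j=18j^2+2$ vertices and $\log t(G_j)/n_j\to z(1)/3$.
\end{lemma}
\begin{proof}
Let $Q_j$ be the surface of a cube with every side divided into $j\times j$ squares. Color its vertices properly black and white. In each square \emph{select} the two sides that run from black to white in counterclockwise direction. Every edge of $Q_j$ is selected in exactly one of its two squares. For each selected side put a new vertex into the square and join it to the two ends of that side. Join the two new vertices of each square, and delete the edges of $Q_j$. The result is $G_j$.

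The faces of $G_j$ are pentagons, one for each edge of $Q_j$. If two edges of $Q_j$ lie on no common square, their pentagons share at most one vertex. Otherwise they are disjoint or meet in exactly one edge. So the embedding is polyhedral and $G_j$ is 3-connected. The old vertices are independent and the new ones induce a matching. Two new vertices have at most one common neighbor, and adjacent ones have none. Hence the girth is five.

Apply the same construction to the $j\times j$ torus grid with $j$ even. Both sequences converge locally to the Cairo tiling. By a theorem of Lyons~\cite[Theorem~3.2]{Lyons}, along a locally convergent sequence of connected graphs of bounded degree and growing order, $\log t/n$ has a limit that depends only on the local limit. So we may count on the torus.

We eliminate the new vertices from the Laplacian by a Schur complement. Each square contributes a block of determinant $3^2-1=8$. Let $u_1,\dots,u_4$ be the values at its vertices in cyclic order, with sides $12$ and $34$ selected. The quadratic form that the square leaves behind is
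\begin{align*}
&\tfrac12(u_1-u_2)^2+\tfrac12(u_3-u_4)^2+\tfrac18(u_1+u_2-u_3-u_4)^2\\
&\qquad=\tfrac38\big((u_1-u_3)^2+(u_2-u_4)^2\big)+\tfrac14(u_1-u_2+u_3-u_4)^2
+\tfrac14(u_2u_3+u_4u_1-u_1u_2-u_3u_4).
\end{align*}
The last terms cancel in the sum over all squares. The remaining form is translation invariant, with eigenvalues
\[
\tfrac32(1-\cos\varphi\cos\psi)+(1-\cos\varphi)(1-\cos\psi)=\tfrac12\big(9-(2+\cos\varphi)(2+\cos\psi)\big),
\]
where $\varphi$ and $\psi$ run over the multiples of $2\pi/j$. By the matrix tree theorem, the number of spanning trees is $8^{j^2}/j^2$ times the product of the nonzero eigenvalues. The only zero of the last expression is at the origin, where it is comparable to $\varphi^2+\psi^2$. So the Riemann sums of its logarithm converge, and $\log t=(z(1)+o(1))j^2$. The torus graph has $3j^2$ vertices.
\end{proof}

By Euler's formula, a connected plane graph whose faces all have length at least five has at most $5(n-2)/3$ edges. Lemmas~\ref{lem:charging}--\ref{lem:lower} and~\eqref{eq:z} therefore give our main theorem.

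\begin{theorem}\label{thm:main}
Let $\beta=(2+\sqrt3)^{2/9}e^{20\Cat/(9\pi)}=2.56144\ldots$. Every planar multigraph with $n$ vertices and at most $5(n-1)/3$ edges has at most $\beta^{n-1}$ spanning trees. In particular $T_5(n)\le\beta^{n-1}$. For infinitely many $n$ there are 3-connected planar graphs of girth five with $n$ vertices and $\beta^{n-o(n)}$ spanning trees. Hence $\alpha_5=\beta$.
\end{theorem}

\section{Further bounds and future work}\label{sec:further}

The dual of the Cairo tiling is the snub square lattice. It is extremal for the dual problem.

\begin{corollary}
A planar multigraph with $n$ vertices and at most $5(n-1)/2$ edges has at most $\beta^{3(n-1)/2}$ spanning trees. In particular, planar graphs of maximum degree five have $O(\beta^{3n/2})$ spanning trees, and the base $\beta^{3/2}=4.0994\ldots$ is best possible.
\end{corollary}
\begin{proof}
We may assume that the graph is connected. After gluing two copies at a vertex and adding loops, we may also assume that it has exactly $5(n-1)/2$ edges. Its dual then has $n^*=3(n-1)/2+1$ vertices, $5(n^*-1)/3$ edges and equally many spanning trees, so Theorem~\ref{thm:main} applies. A graph of maximum degree five meets the edge bound after two leaves are attached. The duals of the graphs $G_j$ are 5-regular with $12j^2$ vertices, which shows sharpness.
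\end{proof}

The other two problems of Buchin and Schulz need none of Section~\ref{sec:solve}. Use the constant shape $q=i\tan\theta$, with $0<\theta<\pi/2$, on every half-edge. Then Proposition~\ref{prop:formula} and~\eqref{eq:halfedge} give
\[
\log t(G)\le\frac{2m}\pi\Big(L(\theta)+L(\tfrac\pi2-\theta)+\theta\log\tan\theta\Big)-(n-1)\log\tan\theta ,
\]
and the bracket equals $\pi M_q\ge0$. Take $\theta=\pi/6$ for $m\le3(n-1)$ and $\theta=\pi/4$ for $m\le2(n-1)$. The resulting bounds per vertex are $15L(\pi/3)/\pi$ and $4\Cat/\pi$. These are the growth rates of the triangular and the square lattice~\cite{Wu,CK}. They are approached by large pieces of the triangular lattice and by the graphs $Q_j$. So
\[
\alpha=e^{15L(\pi/3)/\pi}=5.0295\ldots,\qquad \alpha_4=e^{4\Cat/\pi}=3.2099\ldots,\qquad \alpha_5=2.5614\ldots
\]
are the optimal constants in all three parts of the main theorem of~\cite{BS}. The base of the grid size in the construction of~\cite{RRS} is at most $\max(\alpha^2,\alpha_4^3,\alpha_5^5)$; see~\cite{BS}. The estimate for that construction thus drops from $O(147.7^n)$ to $O(110.3^n)$.

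We have not determined the subexponential factor in $T_5(n)$. We also leave open the exact growth rate for other edge densities between $3/2$ and $2$. Lemma~\ref{lem:local} applies with any number of vertex classes, but a sharp bound requires a tiling on which the charging scheme loses nothing.

\section*{Appendix A: Evaluation of the integral}

We prove~\eqref{eq:z}. For $A_1\ge|A_2|$, the mean of $\log(4A_1-4A_2\cos\psi)$ over $\psi$ is
\[
2\log\big(\sqrt{A_1-A_2}+\sqrt{A_1+A_2}\big).
\]
Put $s=\sin(\varphi/2)$ and $R=\sqrt{1+k^2s^2}$. In our case $A_1-A_2=2(2+W)s^2$ and $A_1+A_2=2(2+W)R^2$. With $\nu=1-k^2=2/(2+W)$, and with $\avg$ denoting the mean over $\varphi$, we obtain
\[
z=\log(4/\nu)+2\avg\log(s+R).
\]
Since $\int_0^{\pi/2}\log(1+\sin u)\,du=2\Cat-\frac\pi2\log2$, the limit at $k=0$ is $8\Cat/\pi$.

Differentiating and using $R^2-s^2=1-\nu s^2$ gives
\[
\nu\frac{dz}{d(k^2)}=1+\avg\frac{\nu s^2}{R(R+s)}
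=\avg\frac1{1-\nu s^2}+\avg\frac sR-\avg\frac s{R(1-\nu s^2)} .
\]
The first mean on the right is $1/k$. In the other two we substitute $u=\cos(\varphi/2)$. They become
\[
\frac2{\pi k}\Big[\arctan\frac{ku}R\Big]_{u=0}^{1}=\frac{2\delta}{\pi k}
\qquad\text{and}\qquad
\frac2{\pi k}\Big[\arctan\frac u{kR}\Big]_{u=0}^{1}=\frac1k-\frac{2\delta}{\pi k}.
\]
So $\nu\,dz/d(k^2)=4\delta/(\pi k)$. Since $d\log W/d(k^2)=1/(k^2\nu)$, we get $dz/d\log W=4k\delta/\pi$.

Equivalently, $dz/d\delta=8\delta/(\pi\cos2\delta)$. Integration by parts gives
\[
z(1)=\frac{8\Cat}\pi+\frac2\pi\int_0^{\pi/3}\frac{u\,du}{\cos u}
=\frac{8\Cat}\pi+\frac23\log(2+\sqrt3)-\frac4\pi\int_{\pi/12}^{\pi/4}\log\cot u\,du .
\]
We have $\int_0^\theta\log\cot u\,du=\sum_{j\text{ odd}}\sin(2j\theta)/j^2$. This equals $\Cat$ at $\theta=\pi/4$. At $\theta=\pi/12$, separating the multiples of three shows that it equals $\frac12\Cat+\frac16\Cat=\frac23\Cat$. Hence
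\[
z(1)=\frac{20\Cat}{3\pi}+\frac23\log(2+\sqrt3)=3\log\beta .
\]

\end{document}
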